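\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage,enumerate}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\newcommand{\one}{\mathbf 1}
\newcommand{\Ex}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\cF}{\mathcal F}

\begin{document}
\title{Rounding fractional matchings and Vizing's theorem for uniform hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a fractional matching in a $k$-uniform hypergraph, in which every vertex set $S$ has weighted degree at most $B^{1-|S|}$, can be rounded to a matching with relative loss $O(\log^2B/B)$. This is optimal up to the logarithmic factor, and it removes the square-root loss in the known bounds from the R\"odl nibble. We deduce that for $k\ge3$, \emph{every} $k$-uniform hypergraph on $n$ vertices with maximum degree $\Delta$ has list chromatic index at most $\Delta+O(n^{k-2}\log^3n)$. This analogue of Vizing's theorem is also optimal up to the logarithmic factor.
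\end{abstract}

\maketitle

\section{Introduction}

A \emph{fractional matching} in a hypergraph $H$ is an assignment of weights $x_e\ge0$ to the edges under which the edges through any vertex have total weight at most $1$. Its \emph{size} is $\sum_e x_e$, and it is \emph{perfect} if the total weight at every vertex equals $1$. Matchings correspond to the case in which all weights are $0$ or $1$. For a vertex set $S$, let $d_x(S)$ be the total weight of the edges containing $S$. Let $\Delta_j=\Delta_j(H)$ be the largest number of edges containing a given set of $j$ vertices, and let $\Delta:=\Delta_1$. A \emph{$k$-graph} is a $k$-uniform hypergraph without repeated edges.

Fractional matchings are central to the study of minimum degree conditions. Alon, Frankl, Huang, R\"odl, Ruci\'nski and Sudakov~\cite{afh} showed that the minimum $\ell$-degree threshold for perfect matchings in $k$-graphs is determined asymptotically by its fractional analogue and a parity obstruction. Treglown and Zhao~\cite{tz} made this exact whenever the parity obstruction dominates. After the proof of Feige's conjecture~\cite{fu,nw}, Han, Lu, Wang and Yuan~\cite{hlwy} determined the threshold exactly for all $k$ and $\ell$. Each of these arguments converts a fractional matching into an integer one at a cost of $o(n)$ vertices (see \cite[Lemma~7]{tz}), and then uses the minimum degree to absorb those vertices. Our subject is the conversion itself: how much has to be lost in a general hypergraph?

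Some loss is forced by \emph{divisibility}. Let $k\ge3$, let $t\ge3$ be odd, and let $n=kqt$. Split $n$ vertices into $2q$ \emph{blocks} of size $t$ and a set $A$ of size $(k-2)qt$. The edges of the $k$-graph $H(n,k,t)$ are all sets consisting of two vertices from one block and $k-2$ vertices from $A$. Every vertex has degree
\[
D=(t-1)\binom{|A|}{k-2}=\Theta(tn^{k-2}),
\]
so the weights $1/D$ form a perfect fractional matching. On the other hand, a matching misses a vertex in each block, and so has at most $q(t-1)=(1-1/t)n/k$ edges. Since $\Delta_2=\Theta(n^{k-2})$, a relative loss of order $\Delta_2/D$ cannot be avoided.

The known upper bounds come from the nibble method of R\"odl~\cite{rodl}. Frankl and R\"odl~\cite{fr} and Pippenger (see~\cite{ps}) showed that a $D$-regular $k$-graph with $\Delta_2$ much smaller than $D$ has a matching missing $o(n)$ vertices. Kahn~\cite{kahnlp} extended this to arbitrary fractional matchings. The error term was then sharpened by Alon, Kim and Spencer~\cite{aks}, Kostochka and R\"odl~\cite{kr}, Vu~\cite{vu}, and Kang, K\"uhn, Methuku and Osthus~\cite{kkmo}. Most recently, Gould and Kelly~\cite{gk} proved that if
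\begin{equation}\label{eq:gk}
\Delta_2\le D/B^2\qquad\text{and}\qquad \Delta_j\le D/B^{j-1}\ \text{ for }3\le j\le k,
\end{equation}
then some matching misses at most $nB^{-1+\gamma}\log^{O_\gamma(1)}D$ vertices, for any fixed $\gamma>0$. They suggest that this is essentially the limit of the pure nibble. For $k\ge3$, none of these bounds gives a relative loss below $\sqrt{\Delta_2/D}$, the square root of the loss in $H(n,k,t)$.

Our main result removes the square root. It applies to arbitrary weights and controls each edge separately.

\begin{thm}\label{thm:main}
Let $k\ge2$ and $B\ge2$. Let $H$ be a hypergraph whose edges are non-empty and have at most $k$ vertices, with repeated edges allowed. Suppose that $x$ is a fractional matching in $H$ such that
\[
d_x(S)\le B^{1-|S|}\qquad\text{for every non-empty }S\subseteq V(H).
\]
Then there is a random matching $M$ in $H$ such that, for every edge $e$,
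\[
\Prob(e\in M)\ge\left(1-10^7k^6\,\frac{\log^2B}{B}\right)x_e .
\]
\end{thm}

In particular, the first condition in \eqref{eq:gk} can be weakened to $\Delta_2\le D/B$, and the number of missed vertices is then $O(n\log^2B/B)$. The weights $1/D$ on $H(n,k,t)$ satisfy the hypothesis with $B=D/n^{k-2}=\Theta(t)$. So for fixed $k\ge3$, Theorem~\ref{thm:main} is optimal up to the factor $\log^2B$.

At most $(k/n)^{j-1}\binom{n-1}{k-1}$ edges of a $k$-graph contain a given $j$-set. Taking $B=pn/k$ therefore gives the following (the statement is trivial if $pn/k<2$).

\begin{cor}\label{cor:flat}
Let $n\ge k\ge2$ and $0<p\le1$. Suppose that a $k$-graph on $n$ vertices has a perfect fractional matching with all weights at most $\big(p\binom{n-1}{k-1}\big)^{-1}$. Then it has a matching that misses at most $10^7k^7p^{-1}\log^2n$ vertices.
\end{cor}

The hypergraphs $H(n,k,t)$ show that the order $p^{-1}$ is needed throughout the range $1/n\ll p\ll1$.

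Next we turn to decompositions into matchings. Write $\chi'(H)$ for the chromatic index of $H$ and $\chi'_{\rm list}(H)\ge\chi'(H)$ for its list chromatic index. Vizing's theorem~\cite{viz} states that $\chi'\le\Delta+1$ for graphs. For $k$-graphs, $\chi'=\Delta$ when $k\mid n$ and $H$ is complete (Baranyai~\cite{bar}), or more generally regular with minimum $(k-1)$-degree at least $(1/2+o(1))n$ (Cheng, Glock and Lane~\cite{cgl}). For general $k$-graphs with $\Delta_2=o(\Delta)$, Pippenger and Spencer~\cite{ps} proved that $\chi'=(1+o(1))\Delta$, and Kahn~\cite{kahnlist} proved the same for $\chi'_{\rm list}$. Molloy and Reed~\cite{mr} showed that
\begin{equation}\label{eq:mr}
\chi'_{\rm list}(H)\le\Delta+O\big(\Delta(\Delta_2/\Delta)^{1/k}\log^4\Delta\big).
\end{equation}
For $\chi'$, the exponent $1/k$ was increased by an amount of order $k^{-3}$ in~\cite{kkmo}. A refinement of \eqref{eq:mr} that uses all the $\Delta_j$ was obtained in~\cite{gk}. From Theorem~\ref{thm:main} we deduce the following.

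\begin{thm}\label{thm:list}
Fix $k\ge2$ and let $D,B\ge2$. Suppose that $H$ is a $k$-uniform hypergraph on $n$ vertices, with repeated edges allowed, and that $\Delta_j(H)\le D/B^{j-1}$ for all $1\le j\le k$. Then
\[
\chi'_{\rm list}(H)\le D+O\left(\frac{D\log^3B}{B}+\sqrt{D\log(nD)}\right).
\]
\end{thm}

Taking $D=\Delta$ and $B=(\Delta/\Delta_2)^{1/(k-1)}$ improves the exponent in \eqref{eq:mr} from $1/k$ to $1/(k-1)$ whenever $k\ge3$ and $\log n\le\log^6\Delta$. A different choice of $B$ gives a bound with no assumption on $H$.

\begin{cor}\label{cor:vizing}
Fix $k\ge3$. Every $k$-graph $H$ on $n$ vertices satisfies
\[
\chi'_{\rm list}(H)\le\Delta(H)+O(n^{k-2}\log^3n).
\]
\end{cor}

Indeed, let $D=\Delta$ and $B=\Delta/n^{k-2}\le n$. If $B<2$, then greedy coloring needs at most $k\Delta=O(n^{k-2})$ colors. Otherwise $\Delta_j\le n^{k-j}\le D/B^{j-1}$ for $j\ge2$ and $\sqrt D\le n^{k-2}$, so Theorem~\ref{thm:list} gives the bound. For dense $H$, the earlier general results give at best an error term of order $n^{k-3/2}$. Moreover,
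\[
\chi'(H(n,k,t))\ge\frac{tD}{t-1}=D+\Omega(n^{k-2}).
\]
So Corollary~\ref{cor:vizing} is optimal up to the logarithmic factor for every order of magnitude of $\Delta$ between $n^{k-2}$ and $n^{k-1}$, even for ordinary colorings.

We do not know whether the logarithmic factors are needed, nor whether the dependence on $n$ can be removed from Theorem~\ref{thm:list}. Nor do we know whether the conditions on sets of size at least three are necessary. For matchings in $k$-graphs with $\Delta_2=1$, Theorem~\ref{thm:main} recovers the bound of~\cite{aks} up to logarithms, but not the further small power gained in~\cite{kkmo} for $k\ge4$.

We now describe the proof. In the nibble, degrees fluctuate by a relative amount $\sqrt{\Delta_2/D}$, and these errors are carried to the end. We instead select one edge at a time and keep an \emph{exact} perfect fractional matching on the remaining vertices. Each vertex holds a small reserve of weight, initially of order $\log^2B/B$. After each selection we restore the vertex sums by a least-squares correction, an analogue of an electrical flow. The reserves keep the resulting linear system invertible, and Lemma~\ref{lem:repair} shows that the corrections have small quadratic variation on every edge. A compensating drift turns all weights into martingales, so the mean correction never has to be computed.

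Several of these ingredients have precedents. Reweighting to restore regularity is the ``regularity boosting'' of~\cite{gklo}. Martingale rounding under linear constraints is familiar from discrepancy theory~\cite{lm,bdgl}, and our process is in the spirit of the localization schemes of~\cite{ce}. The passage from random matchings to colorings in phases follows ideas from online edge coloring~\cite{cpw,bsvw}.

\vspace{2mm}
\noindent\textbf{Notation:}
Logarithms are natural, and implicit constants depend only on $k$ unless a subscript says otherwise. For $f\subseteq U$ we write $\one_f\in\mathbb R^U$ for its indicator vector, and $\one_v:=\one_{\{v\}}$. For $z\in\mathbb R^U$ we put $z(f):=\sum_{v\in f}z_v$. We write $f\sim e$ if $f\cap e\ne\emptyset$. The norm $\|\cdot\|$ is Euclidean.

\section{Proof of Theorem~\ref{thm:main}}

We use Freedman's inequality in the following form.

\begin{thm}\cite{fre}\label{thm:freedman}
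Let $m_0,\dots,m_{N-1}$ be martingale differences with $|m_i|\le R$, whose conditional variances always have sum at most $W$. For $a>0$, the probability that some partial sum has absolute value at least $a$ is at most $2\exp\big(-a^2/(2W+2Ra/3)\big)$.
\end{thm}

A \emph{state} consists of a finite set $U$ and a finite family of \emph{items} $f$ with weights $w_f\ge0$, such that
\begin{equation}\label{eq:state}
\sum_{f\ni v}w_f=1\qquad\text{for every }v\in U.
\end{equation}
Items are non-empty subsets of $U$ of size at most $k$, and different items may be equal as sets. For each $v\in U$, one item equal to $\{v\}$ is designated as the \emph{reserve} at $v$, and its weight is denoted by $s_v$. All other items are \emph{active}. We write $d_w(S)$ for the total weight of the items containing $S$. By \eqref{eq:state}, the items meeting a set $S$ have total weight at most $|S|$.

The next lemma restores \eqref{eq:state} after the vertices of an item are deleted. Note that the sum in (iii) runs over all items, whose total weight is at least $|U|/k$, yet the bound does not depend on $|U|$. We prove the lemma in Section~\ref{sec:repair}.

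\begin{lemma}\label{lem:repair}
Let $0<\sigma\le1$ and $0<\delta\le1/(6k^3)$. Consider a state in which $s_v\ge\sigma$ for all $v$ and $d_w(\{u,v\})\le\delta\sigma$ for all distinct $u,v$. Then there are vectors $z^e\in\mathbb R^U$, one for each item $e$, such that the following hold.
\begin{enumerate}[{\rm(i)}]
\item For every item $e$ and every $v\in U\setminus e$, we have $\sum_{f\ni v,\,f\not\sim e}w_f(1+z^e(f))=1$.
\item For all items $e$ and $f$, we have $|z^e(f)|\le3k^3\delta\le1/2$.
\item For every item $f$, we have $\sum_ew_e\,z^e(f)^2\le20k^5\delta$.
\end{enumerate}
\end{lemma}

\noindent\textbf{Proof of Theorem~\ref{thm:main}.}
Let $n:=|V(H)|$ and $\lambda:=10^5k^6\log^2B/B$. We may assume that $\lambda\le1/100$, since otherwise there is nothing to prove. In particular $B>10^7$. We may also assume that $x_e>0$ for every edge $e$. Set
\[
\delta:=\frac{8}{\lambda B},\qquad h:=\frac{\delta}{64n^2},\qquad\tau_i:=(1+h)^i,
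\]
and let $N$ be the largest integer with $\lambda\tau_N\le1/16$. Then
\begin{equation}\label{eq:par}
\delta\le\frac1{6k^3},\qquad\frac1{32\lambda}\le\tau_N\le B,\qquad Nh\le2\log B.
\end{equation}

We define a random sequence of states at times $0,\dots,N$. At time $0$ we take $U=V(H)$ and $M=\emptyset$. The items are the edges $f$ of $H$, with weights $(1-\lambda)x_f$, together with two singletons at each vertex $v$. One is the reserve, with $s_v=\lambda$. The other is an active \emph{dummy}, with weight $(1-\lambda)(1-d_x(\{v\}))$. From now on, ``edge'' means an edge of $H$.

A state is \emph{good at time $i$} if the following hold.
\begin{enumerate}[(G1)]
\item $d_w(S)\le2(\tau_i/B)^{|S|-1}$ for every $S\subseteq U$ with $|S|\ge2$.
\item $w_f\le2\tau_i^{k-1}x_f$ for every edge $f\subseteq U$.
\item $\lambda\tau_i/4\le s_v\le2\lambda\tau_i$ for every $v\in U$.
\end{enumerate}
The initial state is good at time $0$. Step $i$, for $0\le i<N$, starts from a state that is good at time $i$. It consists of a move followed by a cleaning.

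\smallskip
\emph{The move.} Lemma~\ref{lem:repair} applies with $\sigma=\lambda\tau_i/4$, because $\delta\sigma=2\tau_i/B$. For an active item $e$ and any item $f$, put
\[
J^e_f:=\begin{cases}1-w_e&\text{if }f=e,\\ -w_f&\text{if }f\ne e\text{ and }f\sim e,\\ w_fz^e(f)&\text{if }f\not\sim e.\end{cases}
\]
Then $\sum_{f\ni v}J^e_f=0$ for every $v\in U$. This follows from \eqref{eq:state} if $v\in e$, and from \eqref{eq:state} and Lemma~\ref{lem:repair}(i) otherwise. Let $Z\le n$ be the total weight of the active items. We choose exactly one of the following outcomes.
\begin{itemize}
\item For each active item $e$, with probability $hw_e$ we \emph{select} $e$ and replace $w$ by $w+J^e$.
\item With the remaining probability $1-hZ$ we are \emph{idle} and replace $w$ by
\[
w-\frac{h}{1-hZ}\sum_{e\text{ active}}w_eJ^e .
\]
\end{itemize}
Every outcome preserves \eqref{eq:state}, and
\begin{equation}\label{eq:mart}
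\text{the expected change of each weight in the move is zero.}
\end{equation}
Since $|J^e_f|\le w_f$ for $e\ne f$, an idle move changes $w_f$ by at most $2h(Z+1)w_f\le4hnw_f$. In particular, all weights stay non-negative.

If $e$ is selected, then it now has weight $1$ and all other items meeting it have weight $0$. We delete the vertices of $e$ together with all items meeting $e$, and we add $e$ to $M$ if it is an edge. Thus $M$ is always a matching. The weight of each surviving item has grown by a factor of at most $3/2$.

\smallskip
\emph{The cleaning.} An instance of (G1), (G2) or (G3) \emph{fails} if it is violated, for time $i+1$, after the move. To \emph{discard} an edge means to set its weight to $0$ and add its former weight to the dummy at each of its vertices. This preserves \eqref{eq:state}, does not change any reserve, and does not increase $d_w(S)$ for $|S|\ge2$. We respond to failures as follows.
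\begin{itemize}
\item If (G1) fails at $S$, we discard all edges containing $S$.
\item If (G2) fails at $f$, we discard $f$.
\item If (G3) fails at $v$, we discard all edges containing $v$, and then delete $v$ and the items containing it.
\end{itemize}
The resulting state is good at time $i+1$. A discarded edge never regains positive weight.

\begin{claim}\label{clm:fail}
Any given instance of {\rm(G1)}, {\rm(G2)} or {\rm(G3)} fails during the process with probability at most $2B^{-3k}$.
\end{claim}

\begin{proof}
We associate with the instance a set $S$, a family $\cF$ of items that contain $S$, and an increasing sequence $a_i$.
\begin{itemize}
\item For (G1) at $S$, let $\cF$ consist of all items containing $S$, and let $a_i:=(\tau_i/B)^{|S|-1}$.
\item For (G2) at $f$, let $S:=f$, $\cF:=\{f\}$ and $a_i:=\tau_i^{k-1}x_f$.
\item For (G3) at $v$, let $S:=\{v\}$, let $\cF$ consist of the reserve at $v$, and let $a_i:=\lambda\tau_i$.
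\end{itemize}
As long as $S\subseteq U$, let $X_i$ be the total weight of $\cF$ at time $i$, and let $Y_i:=X_i/a_i$. Then $Y_i\le2$ by goodness. Also $Y_0\le1$, with equality in the third case.

Let $\xi_i$ be the change in the total weight of $\cF$ caused by the move in step $i$. As an exception, set $\xi_i:=0$ if the selected item meets $S$, or if $S\not\subseteq U$ at time $i$. Below, all expectations are conditional on the process up to time $i$. Define the martingale differences
\[
m_i:=\frac{\xi_i-\Ex\xi_i}{a_{i+1}} .
\]

We first show that a failure forces a large partial sum of the $m_i$. Suppose that $S\subseteq U$ at time $i$, and let $\kappa\le|S|$ be the total weight of the active items meeting $S$. Selecting such an item $e$ changes the weight of $\cF$ by $1-X_i$ if $e\in\cF$, and by $-X_i$ otherwise. So \eqref{eq:mart} gives
\[
\Ex\xi_i=\begin{cases}h(\kappa-1)X_i&\text{in the first two cases},\\ h\kappa X_i=h(1-s_v)X_i&\text{in the third case.}\end{cases}
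\]
In all three cases $(X_i+\Ex\xi_i)/a_{i+1}\le Y_i$. Hence, if $S$ survives the move, the weight of $\cF$ after the move is at most $(Y_i+m_i)a_{i+1}$. The cleaning cannot increase this weight. In the third case the cleaning does not change it unless $v$ is deleted, and it is at least $(Y_i+m_i-4h\lambda\tau_i)a_{i+1}$, because $s_vY_i\le4\lambda\tau_i$. Moreover,
\[
\sum_{i<N}4h\lambda\tau_i=4\lambda(\tau_N-1)\le\frac14 .
\]
So if the instance fails, then some partial sum of the $m_i$ has absolute value at least $1/2$.

Next we bound $m_i$ and its variance. If an item $e$ disjoint from $S$ is selected, then $|\xi_i|\le p_e+q_e$, where
\[
p_e:=\sum_{f\in\cF,\,f\sim e}w_f\qquad\text{and}\qquad q_e:=\sum_{f\in\cF}w_f|z^e(f)| .
\]
In the last two cases $p_e=0$. In the first case, (G1) and the inequality $2\tau_i/B\le\delta$ give
\[
p_e\le\sum_{u\in e}d_w(S\cup\{u\})\le2k(\tau_i/B)^{|S|}\le k\delta a_i .
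\]
In the following sums, $e$ runs over the active items disjoint from $S$. We have $\sum_ew_ep_e\le kX_i\le2ka_i$, and so $\sum_ew_ep_e^2\le2k^2\delta a_i^2$. Lemma~\ref{lem:repair}(ii) gives $q_e\le6k^3\delta a_i$. By the Cauchy--Schwarz inequality and Lemma~\ref{lem:repair}(iii),
\[
\sum_ew_eq_e^2\le X_i\sum_{f\in\cF}w_f\sum_ew_e\,z^e(f)^2\le80k^5\delta a_i^2 .
\]
Finally, an idle move has $|\xi_i|\le8hna_i$. Therefore $|\xi_i|\le7k^3\delta a_i$ always, and
\[
\Ex\xi_i^2\le h(4k^2+160k^5)\delta a_i^2+64h^2n^2a_i^2\le200hk^5\delta a_i^2 .
\]
By \eqref{eq:par}, Theorem~\ref{thm:freedman} applies with $R=14k^3\delta$, $W=400k^5\delta\log B$ and $a=1/2$. Since $\delta=8/(10^5k^6\log^2B)$, the probability of failure is at most
\[
2\exp\left(-\frac1{3300k^5\delta\log B}\right)\le2B^{-3k}. \qedhere
\]
\end{proof}

Now fix an edge $f$. Let $u_i$ be its expected weight at time $i$, where a deleted item has weight $0$. Let $\ell_i$ be the expected weight that $f$ loses by being discarded in step $i$. The edge $f$ is selected in step $i$ with probability $hu_i$, so \eqref{eq:mart} gives
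\[
u_{i+1}=u_i-hu_i-\ell_i .
\]
It follows that $u_N\le(1-h)^Nu_0\le u_0/\tau_N\le32\lambda x_f$, and that
\[
\Prob(f\in M)=\sum_{i<N}hu_i=u_0-u_N-\sum_{i<N}\ell_i .
\]
The edge $f$ loses weight by being discarded at most once. This can be caused only by one of at most $2^k$ instances: (G1) at a subset of $f$, (G2) at $f$, or (G3) at a vertex of $f$. By (G2) and \eqref{eq:par}, its weight at that moment is at most $3B^{k-1}x_f$. So Claim~\ref{clm:fail} gives
\[
\sum_{i<N}\ell_i\le2^k\cdot2B^{-3k}\cdot3B^{k-1}x_f\le\lambda x_f .
\]
As $u_0=(1-\lambda)x_f$, we conclude that $\Prob(f\in M)\ge(1-34\lambda)x_f$, which proves the theorem. \qed

\subsection{Proof of Lemma~\ref{lem:repair}}\label{sec:repair}

Let $c:=\delta\sigma\le\delta$, and define the symmetric matrix
\[
G:=\sum_fw_f\one_f\one_f^{\mathsf T}=I+A .
\]
By \eqref{eq:state}, $A$ has zero diagonal, and $A_{uv}=d_w(\{u,v\})$ for $u\ne v$. Each column of $A$ has entries in $[0,c]$ with sum at most $k$, so
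\begin{equation}\label{eq:col}
\|A\one_v\|^2\le kc\qquad\text{for every }v\in U.
\end{equation}
The reserves alone contribute a diagonal matrix with entries at least $\sigma$, and every other term of $G$ is positive semidefinite. Hence all eigenvalues of $G$ are at least $\sigma$.

Fix an item $e$. On $U\setminus e$, define
\[
G^e:=\sum_{f\not\sim e}w_f\one_f\one_f^{\mathsf T}\qquad\text{and}\qquad b^e_v:=\sum_{f\ni v,\,f\sim e}w_f .
\]
Thus $b^e_v$ is the weight that $v$ loses when the items meeting $e$ are deleted. The reserves outside $e$ all contribute to $G^e$, so its eigenvalues are also at least $\sigma$. Put
\[
z^e:=(G^e)^{-1}b^e,
\]
and extend both $z^e$ and $b^e$ by zero on $e$. The sum in (i) equals $1-b^e_v+(G^ez^e)_v=1$, so (i) holds.

\smallskip
For (ii), note that $0\le b^e_v\le kc\le1/2$ and $\sum_vb^e_v\le k^2$. Therefore $\|b^e\|^2\le k^3c$ and $\|z^e\|\le\sqrt{k^3c}/\sigma$. The diagonal entries of $G^e$ are $1-b^e_v$, and its other entries lie between $0$ and the corresponding entries of $A$. So row $v$ of the equation $G^ez^e=b^e$, together with \eqref{eq:col}, gives
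\[
(1-b^e_v)|z^e_v|\le b^e_v+\|A\one_v\|\,\|z^e\|\le k\delta+k^2\delta .
\]
Hence $|z^e_v|\le3k^2\delta$ for every $v$, and (ii) follows.

\smallskip
For (iii), we express every $z^e$ through the single matrix $G$. By \eqref{eq:state},
\[
\sum_{f\not\sim e}w_fz^e(f)\one_f=b^e=\sum_{f\sim e}w_f\one_f-\one_e .
\]
Adding the terms with $f\sim e$ to the left-hand side, we obtain
\begin{equation}\label{eq:Gz}
Gz^e=y^e,\qquad\text{where}\quad y^e:=\sum_{f\sim e}w_f(1+z^e(f))\one_f-\one_e .
\end{equation}

Now fix $v\in U$ and let $\psi:=G^{-1}A\one_v$. Then $G^{-1}\one_v=\one_v-\psi$, and \eqref{eq:col} gives
\begin{equation}\label{eq:energy}
\sum_fw_f\psi(f)^2=\psi^{\mathsf T}G\psi=(A\one_v)^{\mathsf T}G^{-1}(A\one_v)\le\frac{kc}{\sigma}=k\delta .
\end{equation}
If $v\in e$, then $z^e_v=0$. If $v\notin e$, then \eqref{eq:Gz} gives $z^e_v=y^e_v-\psi^{\mathsf T}y^e$. So by (ii),
\[
|z^e_v|\le2b^e_v+2\sum_{f\sim e}w_f|\psi(f)|+|\psi(e)| .
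\]
The items meeting $e$ have total weight at most $k$, so the Cauchy--Schwarz inequality yields
\[
(z^e_v)^2\le12(b^e_v)^2+12k\sum_{f\sim e}w_f\psi(f)^2+3\psi(e)^2 .
\]
We multiply this by $w_e$ and sum over $e$, using that $\sum_{e\sim f}w_e\le k$ for each item $f$. For the first term, we have $\sum_ew_eb^e_v\le k\sum_{f\ni v}w_f=k$ and $b^e_v\le k\delta$. For the other two terms we use \eqref{eq:energy}. This gives
\[
\sum_ew_e(z^e_v)^2\le12k^2\delta+12k^3\delta+3k\delta\le20k^3\delta .
\]
Since $z^e(f)^2\le k\sum_{v\in f}(z^e_v)^2$, part (iii) follows. \qed

\section{An application of Theorem~\ref{thm:main} to list colorings}

In this section we prove Theorem~\ref{thm:list}. Let $H$, $D$ and $B$ be as in its statement. We may assume that $H$ has an edge, so that $n\ge2$ and $D\ge B$. Put
\[
K:=16\cdot10^7k^6,\qquad\Lambda:=\log(nD),\qquad g(d):=K\left(\frac{D\log^2B}{B}+\sqrt{d\Lambda}\right).
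\]
The following lemma nearly halves the maximum degree while wasting few colors.

\begin{lemma}\label{lem:phase}
Let $0<d\le D$ satisfy $g(d)\le d/4$. Let $H'\subseteq H$ have maximum degree at most $d$, and give each of its edges a list of $m:=\lceil d/2\rceil$ colors. Then some edges of $H'$ can be properly colored from their lists so that the uncolored edges have maximum degree at most $d/2+g(d)$.
\end{lemma}

\begin{proof}
Write $g:=g(d)$, $r:=d+g$ and $\eta:=g/(4d)$. The assumption gives $d\ge16K^2\Lambda$ and $g\ge1$, so
\[
d/2\le r-m\le d/2+g .
\]
We process the colors one at a time, in any order. At a given moment, let $i_e$ be the number of processed colors in the list of $e$. Put $x_e:=1/(r-i_e)\le2/d$ if $e$ is uncolored, and $x_e:=0$ otherwise. Let $X_v:=\sum_{e\ni v}x_e$. Initially $X_v\le d/r\le1-2\eta$. We stop if some $X_v$ exceeds $1-\eta$.

Suppose that we have not stopped and that the next color is $\alpha$. Give weight $x'_e:=x_e/(1-\eta)\le4/d$ to each uncolored edge whose list contains $\alpha$. This is a fractional matching. Let $B':=Bd/(4D)$, so that $2\le B'\le B$. For $|S|\ge2$ we have
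\[
d_{x'}(S)\le\frac{4D}{d}B^{1-|S|}\le(B')^{1-|S|}.
\]
The choice of $K$ ensures that $10^7k^6\log^2B'/B'\le\eta$. So Theorem~\ref{thm:main} gives a random matching that contains each of these edges $e$ with probability at least $x_e$. By dropping edges at random, we make each probability exactly $x_e$. We give color $\alpha$ to this matching.

Each $x_e$ is a martingale, since
\[
\left(1-\frac1{r-i_e}\right)\frac1{r-i_e-1}=\frac1{r-i_e}.
\]
At most one edge $e$ at $v$ receives the color $\alpha$. Let $Q:=1/(r-i_e-1)\le2/d$ for this edge, and let $Q:=0$ if there is none. Then $X_v$ changes by $\Ex Q-Q$, where the expectation is conditional on the past. Moreover, $\Ex Q^2$ is at most $(2/d)^3$ times the number of edges at $v$ whose list contains $\alpha$. So the increments of $X_v$ have absolute value at most $2/d$, and their conditional variances have sum at most $(2/d)^3dm\le8/d$. By Theorem~\ref{thm:freedman}, the probability that $X_v$ ever exceeds $1-\eta$ is at most
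\[
2\exp(-\eta^2d/17)\le2\exp(-K^2\Lambda/272)<1/n .
\]
Hence, with positive probability, all colors are processed and $X_v\le1$ for every $v$ at the end. At that point every uncolored edge has $x_e=1/(r-m)$. So every vertex lies in at most $r-m$ uncolored edges.
\end{proof}

\noindent\textbf{Proof of Theorem~\ref{thm:list}.}
Let $T:=D\log^3B/B+\sqrt{D\Lambda}$. Greedy coloring shows that $\chi'_{\rm list}(H)\le kD$, so we may assume that $\Lambda\le D$, and hence $\Lambda\le T$.

Let $d_0:=D$. As long as $g(d_i)\le d_i/4$, put
\[
d_{i+1}:=d_i/2+g(d_i)\le3d_i/4 .
\]
For every such $i$ we have $d_i\ge D/B$. So the sequence ends with some $d_t$, where $t\le1+4\log B$. Since the $d_i$ decrease geometrically,
\[
\sum_{i<t}g(d_i)=O(T)\qquad\text{and}\qquad d_t<4g(d_t)=O(T).
\]
Let $m_i:=\lceil d_i/2\rceil$ for $i<t$, and let $m_t:=\lceil kd_t+\Lambda\rceil$. Then $m_i\ge\Lambda$ for all $i$. Put
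\[
L_i:=m_i+K\sqrt{m_i\Lambda}\qquad\text{and}\qquad L:=\sum_{i\le t}L_i .
\]
As $d_i/2=d_i-d_{i+1}+g(d_i)$ for $i<t$, we have $L\le D+O(T)$.

Suppose that every edge of $H$ has a list of at least $L$ colors. Assign each color independently to one of the palettes $0,\dots,t$, choosing palette $i$ with probability $L_i/L$. By Chernoff's inequality, a given list has fewer than $m_i$ colors in palette $i$ with probability at most
\[
\exp\left(-\frac{(L_i-m_i)^2}{2L_i}\right)\le e^{-K\Lambda/4}.
\]
There are at most $nD$ edges, and $nD(t+1)\le e^{5\Lambda}$. So we can fix an assignment in which every list has at least $m_i$ colors in palette $i$, for every $i$.

For $i=0,\dots,t-1$ in turn, apply Lemma~\ref{lem:phase} to the uncolored edges, with $d=d_i$ and with $m_i$ colors from palette $i$ in each list. After this, the uncolored edges have maximum degree at most $d_t$. Each of them meets fewer than $kd_t\le m_t$ others, so they can be colored greedily from palette $t$. The palettes are disjoint, so the resulting coloring of $H$ is proper. \qed

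\end{document}
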